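\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\bR{\mathbf{R}}
\def\bC{\mathbf{C}}
\def\bZ{\mathbf{Z}}
\def\bQ{\mathbf{Q}}
\def\bS{\mathbf{S}}
\def\cF{\mathcal{F}}
\def\cB{\mathcal{B}}
\def\cP{\mathcal{P}}
\def\Jst{J_{\mathrm{st}}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Levi-flat CR structures on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every almost CR structure of codimension one on a closed orientable manifold is homotopic to a smooth Levi-flat CR structure. Thus such a manifold has a codimension one foliation by complex manifolds exactly when it is almost contact. The proof uses a holomorphic Haefliger structure to confine the failure of integrability to standard defects, and then removes the defects by inserting the manifold into itself.
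\end{abstract}
\maketitle

\section{Introduction}

An almost CR structure of codimension one on a manifold $M^{2n+1}$ is a field of hyperplanes $H\subset TM$ together with a complex structure $J$ on the bundle $H$. When $M$ is oriented this is, up to homotopy, an almost contact structure. Two integrability conditions can be imposed on such a pair. The first is that $H$ be tangent to a foliation. The second is that $J$ then make each leaf a complex manifold. When both hold, the pair is a Levi-flat CR structure, also called a foliation by complex manifolds.

Thurston \cite{Th} proved that on a closed manifold the first condition can always be achieved by a homotopy. Can the two be achieved together? For $n=1$ the second is automatic, and the answer goes back to Wood \cite{Wo}. For $n\geq 2$ it is an overdetermined system, and the general existence theorems have concerned open manifolds. Landweber \cite{La} and Adachi \cite{Ad} deformed almost complex structures to complex structures when the higher homology vanishes; see also \cite{Sa}. Jacobowitz and Landweber \cite{JL} did the same for CR structures. In codimension one their hypothesis is $H_p(M;\bZ)=0$ for $p\geq n+2$. It excludes closed manifolds when $n\geq 2$, and their conclusion says nothing about the Levi form.

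On closed manifolds, Levi-flat structures have come from special constructions, such as fibrations and group actions. Meersseman and Verjovsky \cite{MV1} proposed one on $S^5$, but later found that it lives on a manifold with nontrivial fundamental group \cite{MV2}, so that the question remained open even for this sphere. We answer it for all closed orientable manifolds and in every homotopy class.

The argument has two steps. In the first (Sections \ref{defects} and \ref{absorb}) we assume that $(H,J)$ is the normal bundle of a holomorphic Haefliger structure. Starting from a minimal foliation given by Meigniez \cite{Me} and from the wrinkling theorem of Eliashberg and Mishachev \cite{EM1}, we make $J$ integrable outside defects taken from a finite list. Defects of the same type can be strung together into one tube. We remove the tube and glue its boundary to a copy of that boundary which was placed in $M$ beforehand. The copy is arranged so that this operation changes neither the manifold nor the homotopy class. In the second step (Sections \ref{classifying} and \ref{lift}) we show that the Haefliger structure always exists.

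Several ideas are borrowed. Prolonging holes along transversals is due to Thurston \cite{Th}. Reducing to a finite list of holes, which are then absorbed at a prepared site, is the scheme of Borman, Eliashberg and Murphy \cite{BEM}. The gluing is reminiscent of Hirsch's foliation \cite{Hi} and of Kuperberg's self-insertion \cite{Ku}. The second step uses the transfer as in the Becker--Gottlieb approach \cite{BG} to Segal's splitting theorem \cite{Se}, together with the quotient construction of toric geometry.

The main result is the following.

\begin{theorem}\label{mainresult}
Let $M^{2n+1}$ be a closed orientable manifold. Then every almost CR structure of codimension one on $M$ is homotopic to a $C^\infty$ Levi-flat CR structure.
\end{theorem}

\section{The basics}\label{basics}

Manifolds and maps between them are $C^\infty$. In view of \cite{Wo} we assume $n\geq 2$. We also assume that $M$ is connected and oriented, so that $H$ is cooriented. All foliations of $M$ and of related manifolds are cooriented and of codimension one.

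\begin{description}
\item[An almost CR structure] will mean a pair $\sigma=(H,J)$ as above. It is equivalent to the subbundle $B\subset\bC\otimes TM$ on which $J=-i$.
\item[A Levi-flat structure] is one for which there are local coordinates $(t,z)\in\bR\times\bC^n$ such that $B$ is spanned by the $\partial/\partial\overline z_j$. Then $B$ and $B\oplus\overline B$ are involutive. We also say that $\sigma$ is \emph{integrable} on an open set if it is Levi-flat there.
\item[A leaf-preserving embedding] of a subset of $\bR\times\bC^n$ in a foliated manifold is an embedding which carries the cooriented hyperplanes $dt=0$ to the tangent planes of the leaves.
\end{description}
The standard complex structure of $\bC^n$ is $\Jst$. A homotopy of hyperplane fields lifts to a homotopy of almost CR structures, and we use this without comment.

\begin{theorem}[{\cite[Theorem A]{Me}}]\label{meigniez}
On a closed connected manifold of dimension at least $4$, every cooriented hyperplane field is homotopic to the tangent field of a smooth foliation all of whose leaves are dense.
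\end{theorem}

We shall need transversals in prescribed homotopy classes. The next lemma is Novikov's classical argument, applied in the universal cover.

\begin{lemma}\label{transitive}
Suppose that every leaf of a foliation of a connected manifold meets a null-homotopic closed transversal. Then every path is homotopic, with fixed endpoints, to a positive transversal.
\end{lemma}

\begin{proof}
In the universal cover write $p\to q$ if there is a positive transversal from $p$ to $q$. This relation is transitive, and is not affected by moving $p$ or $q$ within its leaf. So $p\to q$ for all $p,q$ in the open set formed by the leaves that meet a given closed transversal. These open sets cover a connected space. Hence $p\to q$ for all $p$ and $q$.
\end{proof}

\begin{lemma}\label{plug}
There is a foliation of $S^1\times D^{2n}$ with the following properties. It is the product foliation by discs near the boundary. Its tangent field is homotopic to that of the product foliation, relative to a neighborhood of the boundary. Its interior contains a null-homotopic closed transversal that meets every leaf.
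\end{lemma}

\begin{proof}
Apply Theorem \ref{meigniez} to the tangent field of the product foliation of $S^1\times S^{2n}$. The resulting foliation has a closed transversal $\gamma$. If $\gamma$ is not null-homotopic, its preimage in the universal cover consists of finitely many lines. A dense leaf meets $\gamma$ infinitely often, so a lift of this leaf meets one of the lines twice. This gives a closed transversal in the cover. Thus we may assume that $\gamma$ is null-homotopic. It meets every leaf.

By Lemma \ref{transitive} and general position, there is an embedded positive transversal, disjoint from $\gamma$, which is isotopic to $S^1\times\mathrm{pt}$. After an isotopy, the foliation is therefore the product foliation on a tube $S^1\times D'$ disjoint from $\gamma$. Since $\pi_1(S^{2n})=\pi_2(S^{2n})=0$, the homotopy of hyperplane fields can be made constant on this tube. Now remove a smaller open tube. The leaves lose only disjoint discs and so remain connected.
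\end{proof}

\section{Haefliger structures}\label{haefliger}

\begin{definition}
A \emph{holomorphic Haefliger structure} of codimension $n$ on a space consists of an open covering by sets $O_\alpha$, continuous maps $f_\alpha:O_\alpha\to\bC^n$, and for each $x\in O_\alpha\cap O_\beta$ a germ $\gamma_{\alpha\beta}(x)$ of biholomorphism taking $f_\beta(x)$ to $f_\alpha(x)$. For $x$ in a small open set the germs come from a single biholomorphism, and $\gamma_{\alpha\beta}\gamma_{\beta\delta}=\gamma_{\alpha\delta}$. The derivatives of the $\gamma_{\alpha\beta}$ define the \emph{normal bundle} $\nu$.
\end{definition}

On a manifold $M$, neighborhoods of the graphs of the $f_\alpha$ glue together to a manifold over $M$, the \emph{graph} of the structure, and the $f_\alpha$ define a section of it; see \cite{Ha2} or \cite[Section 4]{JL}. Any $C^0$-close section defines a Haefliger structure with the same transition maps. In particular we may take the $f_\alpha$ to be smooth.

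Suppose that $H$ is tangent to a foliation $\cF$ and that $\Phi:(H,J)\to\nu$ is a complex isomorphism. The leafwise differentials of the $f_\alpha$ define another bundle map $H\to\nu$. We say that $\Phi$ is \emph{holonomic} on an open set if the two maps agree there. On such a set $(H,J)$ is integrable, because $f_\alpha$ and a first integral of $\cF$ form a Levi-flat chart.

The first step of the proof is the following.

\begin{theorem}\label{step1}
Let $(H,J)$ be an almost CR structure on the closed manifold $M$. If the complex bundle $(H,J)$ is isomorphic to the normal bundle of a holomorphic Haefliger structure, then $(H,J)$ is homotopic to a Levi-flat structure.
\end{theorem}

Its proof occupies Sections \ref{defects} and \ref{absorb}.

\section{An application of wrinkling}\label{defects}

We first describe the models for the defects. Write $\bC^n=\bR^d\times\bR$ with $d=2n-1$ and coordinates $(y,u)$. Let $|y|$ be the maximum norm, and put $m=3^d$. Choose a smooth function $\rho\geq0$ with support in $\{|y|<1\}$ such that
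\[
\sum_{k\in\bZ^d}\rho(y-k)=4m+1.
\]
Let $\Lambda_1,\dots,\Lambda_m$ be the cosets of $3\bZ^d$ in $\bZ^d$, and set $\Lambda_{j+m}=\Lambda_j$. Define
\[
h_0=0,\qquad h_j(y)=h_{j-1}(y)+4-\sum_{k\in\Lambda_j}\rho(y-k).
\]
Then $h_{j+m}=h_j-1$, so there is a constant $C$ with
\begin{equation}\label{descent}
h_j\leq C-j/m\qquad (j\geq0).
\end{equation}
Choose a smooth function $\chi$ with support in $(2,4)$, equal to $1$ near $3$, nondecreasing on $[2,3]$ and nonincreasing on $[3,4]$. For $j\geq1$, $k\in\Lambda_j$ and $0\leq s\leq 1$ put
\begin{align*}
w^{j,k}_s(y,u)&=\bigl(y,\ u-s\rho(y-k)\chi(u-h_{j-1}(y))\bigr),\\
P^{j,k}&=\{|y-k|\leq1,\ 2\leq u-h_{j-1}(y)\leq3\}.
\end{align*}
The $u$-derivative of the last component is $1-s\rho\chi'$. Replacing this entry of $dw^{j,k}_s$ by $1-s\rho\min(\chi',0)$ gives a smooth field of isomorphisms $\Phi^{j,k}_s$. It equals $dw^{j,k}_s$ outside a compact subset of $\Int P^{j,k}$.

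Up to translation these objects depend only on the class $i$ of $j$ modulo $m$. For each $i$ choose a smooth closed ball in $\Int P^{j,k}$ whose interior contains the compact set just mentioned, as well as a point outside the support of $w^{j,k}_1$. Translate this point to the origin. We obtain $w_{i,s}$, $\Phi_{i,s}$ and a ball $D_i$. Put $J_{i,s}=\Phi_{i,s}^*\Jst$. Fix a round closed ball $E$, centered at $0$, whose interior contains all the $D_i$ and the supports of all the $w_{i,s}$. Then:
\begin{itemize}
\item $J_{i,0}=\Jst$, and every $J_{i,s}$ equals $\Jst$ near $0$ and outside a compact subset of $\Int E$;
\item outside a compact subset of $\Int D_i$ we have $\Phi_{i,s}=dw_{i,s}$, so that $J_{i,s}$ is integrable there.
\end{itemize}
These models depend only on $n$.

\begin{definition}
A \emph{defect of type $i$} of an almost CR structure $(T\cF,J)$ is a leaf-preserving embedding $e$ of a neighborhood of
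\[
([a,b]\times D_i)\ \cup\ \bigl(([a,a']\cup[b',b])\times E\bigr),\qquad a<a'<b'<b,
\]
such that $e^*J=J_{i,\alpha(t)}$ on the slice at height $t$. Here $\alpha$ is smooth with values in $[0,1]$, equal to $0$ near $a$ and $b$, and equal to $1$ near $[a',b']$. We identify the defect with the image of the displayed set. Its \emph{core} is $e([a,b]\times D_i)$ and its \emph{axis} is $t\mapsto e(t,0)$.
\end{definition}

\begin{theorem}\label{standard}
Let $\cF$ be a foliation of $M$, and let $\Phi$ be an isomorphism of $(T\cF,J)$ with the normal bundle of a holomorphic Haefliger structure. Suppose that $\Phi$ is holonomic near a compact set $K$. Then $J$ is homotopic, relative to a neighborhood of $K$, to a structure which is integrable outside the cores of finitely many disjoint defects in $M\setminus K$.
\end{theorem}

We begin with the special case in which all the work takes place in one box. Let
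\begin{align*}
\cB&=[-2,2]\times\{|y|\leq2R\}\times[z_0,z_1],\\
\cB'&=(-1,1)\times\{|y|<R\}\times(z_0,z_1),
\end{align*}
with coordinates $(t,y,z)$, foliated by the level sets of $t$. Call a field of matrices \emph{vertical} if it has the form $\left(\begin{smallmatrix}I&0\\ *&p\end{smallmatrix}\right)$ with $p>0$. Below, $d$ denotes the leafwise differential.

\begin{lemma}\label{box}
Let $G=(y,F):\cB\to\bC^n$, and let $\Phi$ be a vertical field equal to $dG$ outside a compact subset of $\cB'$. Put $f(t,y)=F(t,y,z_0)$. Suppose that
\[
|f(t,y)-f(t,y')|\leq|y-y'|,\qquad F(t,y,z_1)\geq f(t,y)-R/(5m).
\]
Then $\Phi^*\Jst$ is homotopic, relative to a neighborhood of $\partial\cB$, to a structure which is integrable outside the cores of finitely many disjoint defects in $\Int\cB$.
\end{lemma}

\begin{proof}
Vertical fields form a convex set. So it is enough to find a vertical field, equal to $\Phi$ near $\partial\cB$, whose almost complex structure has the required form.

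Choose $b\geq0$ with compact support in $\cB'$ such that $\partial_zF+b>0$. Put
\[
F_0=F+\int_{z_0}^z b\,dz,\qquad \beta(t,y)=\int_{z_0}^{z_1}b\,dz .
\]
The map $(y,F_0)$ is a leafwise embedding, but its top face is too high by $\beta$. We have $F_0(t,y,z_1)\geq f+\delta$ for some $\delta>0$. The hypotheses and the conclusion are invariant under homotheties of $\bC^n$. We may therefore assume that $R$ and $\delta$ are as large as we please in comparison with $C$ and the radius of $E$. We shall insert models, one above another, until there is room to lower the top face.

\emph{One insertion.} Suppose that some models have been inserted, giving a map $G'=(y,F')$. Suppose that, for $t$ in an interval $T'$ containing $[-1,1]$ in its interior, these occupy copies of the sets $P^{j,k}$, outside which $\partial_zF'>0$. For $t\in T'$ let $\ell(t,y)$ be the value of $F'$ at the highest point of these copies over $(t,y)$. If there is no such point, put $\ell=f$ and use the bottom of the box instead. Then $G'$ maps the part of the slice lying strictly above these points diffeomorphically onto the \emph{free region}
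\[
\{(y,u):\ |y|<2R,\ \ \ell(t,y)<u<F_0(t,y,z_1)\}.
\]
Let $\kappa_t$ be the inverse map. Suppose that $k\in\Lambda_j$, $|k|\leq3R/2$, and
\begin{equation}\label{hyp}
\ell\leq f+C\ \text{ everywhere},\qquad \ell\leq f+h_{j-1}\ \text{ for }|y-k|\leq1 .
\end{equation}

Consider two vertical translates of the model $(j,k)$. In the \emph{high} position the center of its ball $E$ is at height $f(t,k)+\delta/2$. The whole ball then lies in the free region. The \emph{low} position is the translate by $f(t,k)$. Since $f$ is $1$-Lipschitz, \eqref{hyp} shows that $P^{j,k}$ and the support of $w^{j,k}_s$ then lie in the free region. The same holds in every intermediate position, because the free region meets each vertical line in an interval.

As $t$ moves from either end of $T'$ towards $[-1,1]$, first let $\alpha(t)$ increase from $0$ to $1$ with the model in the high position. Then move the model to the low position, and keep it there on a smaller interval $T''$ which still contains $[-1,1]$ in its interior. If $\tau_t$ denotes the translation used, replace $G'$ on the image of $\kappa_t$ by
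\[
\tau_t\circ w^{j,k}_{\alpha(t)}\circ\tau_t^{-1}\circ G'.
\]
Replace its differential by the vertical field obtained in the same way from $\Phi^{j,k}_{\alpha(t)}$. The maps $\kappa_t\tau_t$ define a defect. It is disjoint from the earlier defects, and these are not disturbed.

For $t\in T''$ the function $\ell$ has changed only for $|y-k|\leq1$. There its new value is taken on the top face of $P^{j,k}$, and is
\begin{equation}\label{new}
f(t,k)+h_{j-1}(y)+3-\rho(y-k)\ \leq\ f(t,y)+h_j(y).
\end{equation}
In particular the first inequality of \eqref{hyp} persists.

\emph{The order of the insertions.} Put $\Pi_j=\{|y|\leq 3R/2-2j\}$ and $j_0=\lfloor R/4\rfloor$. At stage $j=1,\dots,j_0$ insert, one at a time, the models $(j,k)$ for which $k\in\Lambda_j$ and the cube $|y-k|\leq1$ lies in $\Pi_{j-1}$. These cubes are disjoint. We claim that after stage $j$
\[
\ell\leq f+h_j\quad\text{on }\Pi_j .
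\]
This holds for $j=0$, and the claim for $j-1$ supplies \eqref{hyp} at stage $j$. If $y\in\Pi_j$ lies in a cube centered on $\Lambda_j$, that cube is contained in $\Pi_{j-1}$ and \eqref{new} applies. Otherwise $\ell(t,y)$ is unchanged and $h_j(y)=h_{j-1}(y)+4$. This proves the claim.

\emph{Lowering the top face.} Let $F_1$ be the function obtained after stage $j_0$. The set $\Pi_{j_0}$ contains $\{|y|\leq R\}$. Since $R$ is large, \eqref{descent} gives
\[
\ell<f-R/(5m)\leq F(t,y,z_1)=F_1(t,y,z_1)-\beta\qquad(|t|\leq1,\ |y|\leq R).
\]
So on each vertical segment over $\supp\beta$, the integral of $\partial_zF_1$ over the part above the inserted copies exceeds $\beta$. Hence there is a function $c\geq0$, with compact support in $\cB'$ and strictly above these copies, such that $c<\partial_zF_1$ on $\supp c$ and $\int_{z_0}^{z_1}c\,dz=\beta$. Indeed, locally in $(t,y)$ we can take $c=\beta(t,y)c_0(z)$, and the conditions are preserved by partitions of unity in $(t,y)$.

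The function $F_2=F_1-\int_{z_0}^zc\,dz$ equals $F$ near $\partial\cB$ and equals $F_1$ near the defects. Its $z$-derivative is positive outside the cores. The required field is $d(y,F_2)$ outside the cores and the model field inside them.
\end{proof}

To reduce Theorem \ref{standard} to this lemma we use wrinkles. Consider maps between manifolds of the same dimension, fibered over a one-dimensional base. Such a map is \emph{wrinkled} if it is a fiberwise local diffeomorphism except in finitely many disjoint open sets, in each of which it is fiberwise equivalent to
\[
(t,y,z)\mapsto\bigl(t,\ y,\ z^3+3(t^2+\textstyle\sum y_j^2-1)z\bigr)
\]
on a neighborhood of the closed unit ball. Its \emph{regularized differential} is obtained by replacing the $z$-derivative of the last component, near that ball, by a positive function.

\begin{theorem}[\cite{EM1}; see {\cite[Theorem 4.4.2]{EM2}}]\label{wrinkling}
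Let $g_0$ be a fibered map, covered by an isomorphism $\Phi_0$ of the tangent bundles of the fibers. Suppose that $\Phi_0$ is the fiberwise differential of $g_0$ near a closed set. Then there is a wrinkled map which equals $g_0$ near that set, and whose regularized differential is homotopic to $\Phi_0$ relative to that set. It can be chosen $C^0$-close to $g_0$ and with arbitrarily small wrinkles.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{standard}]
\emph{Step 1.} We arrange that the maps $f_\alpha$ are leafwise wrinkled, with $\Phi$ their regularized differential, without changing anything near $K$. Here $J$ is always the pullback of the complex structure of $\nu$ by $\Phi$.

Cover $M$ by compact sets $K_1,\dots,K_l$, each inside a flow box over which a fixed neighborhood of the section of the graph lies in one chart. Suppose that the goal has been reached near a compact set $K'$ which contains $K_1,\dots,K_{i-1}$ and a neighborhood of $K$, and has its wrinkles in its interior. Delete from $K'$ small open neighborhoods of these wrinkles. Apply Theorem \ref{wrinkling} in the $i$th box, relative to what is left of $K'$, and keep the old data on the deleted neighborhoods. (To work on a closed manifold, first extend the data from a compact part of the box to a torus $T^{2n+1}\to S^1$.) Cut off the resulting homotopy outside a neighborhood of the union of $K_i$ and the new wrinkles that meet it. The section moves by a $C^0$-small amount and so stays in the graph. After $l$ such moves we are done.

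\emph{Step 2.} It remains to treat a neighborhood of one wrinkle. There the chart has the form $g=\psi(t,y,\varphi(t,y,z))$, where $\psi$ is a diffeomorphism onto an open subset of $\bC^n$ for each $t$, and $\partial_z\varphi>0$ outside a compact set. The map $g$ immerses the hypersurfaces on which $t$ and $z$ are constant. The last variable of $\psi$ singles out a positive side of their images. Call an isomorphism $T\cF\to\bC^n$ \emph{admissible} if it agrees with $dg$ on these hypersurfaces and sends $\partial_z$ to the positive side.

Admissibility is a convex condition. The regularized differential is admissible, and $dg$ is admissible exactly where $\partial_z\varphi>0$. So, at the cost of a compactly supported homotopy of $J$, we may change $\varphi$ by a $C^0$-small function of compact support, and then take for $\Phi$ any admissible field which equals the differential outside a compact set.

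Choose $b\geq0$ of compact support with $\partial_z\varphi+b>0$. At a point $p\in\supp b$ choose $A\in U(n)$ which takes the image hyperplane to $\{u=0\}$ and its positive side to $\{u>0\}$. Write $Ag=(y',F)$. Then $(t,y',z)$ are coordinates near $p$, and $\partial_{y'}F(p)=0$. Choose a small open cube $Q$ centered at $p$ such that these are coordinates near the closure of $3Q$, and $\sum_j|\partial F/\partial y'_j|<1$ there. Cover $\supp b$ by finitely many such cubes $Q_i$, with unitary maps $A_i$. Write $b=\sum b_i$, where $b_i\geq0$ has compact support in $Q_i$.

Choose disjoint closed intervals $I_i\subset(0,1)$, and $1$-periodic functions $\theta_i\geq0$ of mean $1$ with support in $\Int I_i+\bZ$. Let $\Theta_i$ be a primitive of $1-\theta_i$; it is periodic. For large $N$ put
\[
\tilde\varphi=\varphi+N^{-1}\sum_i b_i\,\Theta_i(Nz).
\]
Then
\[
\partial_z\tilde\varphi=\partial_z\varphi+b-\sum_i b_i\,\theta_i(Nz)+O(N^{-1}),
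\]
with the error supported in $\supp b$. Thus $\partial_z\tilde\varphi>0$ except at points where, for some $i$, we have $Nz\in\supp\theta_i$ and the point lies in $\supp b_i$.

Let $\tilde g$ be the corresponding map. As $N\to\infty$, $\tilde g$ and $\partial_y\tilde g$ converge uniformly to $g$ and $\partial_yg$, while $\partial_z\tilde g$ stays bounded. Write $A_i\tilde g=(\tilde y',\tilde F)$. For large $N$ the functions $(t,\tilde y',z)$ are coordinates on a region whose image is the closed cube $2Q_i$. In these coordinates $\supp b_i$ still lies in $Q_i$, the function $\tilde F$ is $1$-Lipschitz in $\tilde y'$, and $\partial_z\tilde F$ is bounded independently of $N$.

Cut from this region the slabs $Nz\in I_i+k$, $k\in\bZ$, which meet $\supp b_i$. All the slabs, for all $i$, are disjoint, and each has thickness less than $1/N$. After an affine change of $t$ and a translation, each is a box $\cB$ as in Lemma \ref{box}, with $R$ independent of $N$. The points where $\partial_z\tilde\varphi\leq0$ form a compact subset of the union of the sets $\cB'$. We may choose the admissible field $\Phi$ to be $d\tilde g$ outside a compact subset of this union, with $A_i\Phi$ vertical on each slab. Across a slab $\tilde F$ changes by $O(N^{-1})$. So for large $N$, Lemma \ref{box} applies to every slab, and this completes the proof.
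\end{proof}

\section{Absorbing the defects}\label{absorb}

We isolate the argument which controls the homotopy class. A \emph{tube} in a manifold $\Omega^{2n+1}$ is a proper embedding $e$ of $(0,1)\times D$, where $D\subset\bC^n$ is a closed ball containing $0$ in its interior. Suppose that $e^*\sigma$ is the standard structure of $\bR\times\bC^n$ along the axis. Then the derivatives of $e$ lift the axis to a path in the bundle of complex frames of $\sigma$. We call this path the \emph{framed axis}.

\begin{lemma}\label{isotopy}
Let $\sigma_s$, $0\leq s\leq1$, be a compactly supported homotopy of almost CR structures on $\Omega$. Let $e$ and $e'$ be two finite families of disjoint tubes which agree near their ends, with $e^*\sigma_0=e'^*\sigma_1$ standard along the axes. Suppose that their framed axes are joined by a homotopy, fixed near the ends, of paths of complex frames of $\sigma_s$. Then there is a compactly supported diffeomorphism $\phi$ with $\phi\circ e=e'$, such that $\phi^*\sigma_1$ is homotopic to $\sigma_0$ by a compactly supported homotopy which is constant on the tubes $e$.
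\end{lemma}

\begin{proof}
Since $\dim\Omega\geq5$, we may assume that the underlying homotopy of the axes is an isotopy. Complete the complex frames to real frames by a positive transverse vector, equal to the velocity of the axis on the boundary of the parameter square. Since $\pi_2(S^{2n})=0$, this family of real frames is homotopic, relative to the boundary of the square, to a family in which the added vector is the velocity everywhere.

By the tubular neighborhood and isotopy extension theorems, there is a compactly supported isotopy $\phi_s$ with $\phi_1e=e'$ such that the derivatives of $\phi_se$ along the axes form this last family. Restricted to an axis, $(\phi_se)^*\sigma_s$ is a map of the square to the space of linear almost CR structures. It is constant on the boundary, and by construction it is null-homotopic relative to the boundary. The tubes retract onto their axes. So the homotopy $\phi_s^*\sigma_s$ can be deformed, with fixed endpoints, to one which is constant on the tubes. Take $\phi=\phi_1$.
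\end{proof}

\begin{proof}[Proof of Theorem \ref{step1}]
\emph{Step 1: preparing the sites.} By Theorem \ref{meigniez} we may assume that $H$ is tangent to a foliation with dense leaves. Choose $m$ disjoint closed transversals, with disjoint product neighborhoods $S^1\times E$ whose discs are oriented as the leaves are. Here $S^1=\bR/2\bZ$. In the $i$th neighborhood put
\[
\Sigma_i=[0,1]\times\partial D_i,\qquad K_i=[0,1]\times(E\setminus\Int D_i),
\]
and let $\Sigma$ and $K$ be the unions over $i$.

The box $[0,1]\times E$ is contractible. After a homotopy, $J=J_{i,1}$ near it. Any two Haefliger structures with normal bundle $(H,J)$ on a ball are homotopic, compatibly with the identifications of their normal bundles (see Theorem \ref{connectivity}). So we may assume that near this box the Haefliger structure is given by the single chart $(t,x)\mapsto w_{i,1}(x)$, and that its normal bundle is identified with $(H,J)$ by $\Phi_{i,1}$. This identification is holonomic near $K_i$.

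Now replace the foliation inside each $S^1\times D_i$ by that of Lemma \ref{plug}. This changes $(H,J)$ by a homotopy which is constant near $K$. Call the new foliation $\cF$ and apply Theorem \ref{standard}. We obtain a structure $\sigma_M$, homotopic to the original one, which is integrable outside the cores of finitely many defects in $M\setminus K$. Near $K_i$ it is the product of $J_{i,1}$ with the $t$-axis.

\emph{Step 2: an auxiliary manifold.} For each $i$ take a new copy of $(0,1)\times E$. Glue it to $M\setminus\Sigma$ by the identity of $(0,1)\times(E\setminus D_i)$, and call the result $\Omega$. Thus we have cut $M$ along $\Sigma_i$ and attached a new solid cylinder to the outer side of the cut. The old inside remains part of $\Omega$, and is no longer attached along $\Sigma_i$.

The space $\Omega$ is Hausdorff. Indeed, if a sequence in the glued part converges in the new cylinder to a point outside the glued part, then its limit in $M$ lies in $\Sigma$. So $\Omega$ is a connected open manifold. Let $e_i:(0,1)\times E\to\Omega$ be the inclusions of the new cylinders. They are proper on $(0,1)\times D_i^+$ in the relevant sense: the ends $t\to0,1$ of $(0,1)\times D_i$ leave every compact set, and everything below is constant near these ends. Here $D_i^+\subset\Int E$ is a ball slightly larger than $D_i$. We have
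\begin{equation}\label{complement}
\Omega\setminus\bigcup_i e_i((0,1)\times D_i)=M\setminus\Sigma .
\end{equation}
Extend $\sigma_M$ to a structure $\sigma_0$ on $\Omega$ by using $J_{i,1}$ on the new cylinders.

Every leaf of $\Omega$ meets a null-homotopic closed transversal. For a leaf which enters an old inside $S^1\times\Int D_i$, this is Lemma \ref{plug}. Every leaf meeting a new cylinder also meets the outside of the old ones. A leaf of the original foliation is dense, and remains connected when its discs in the $S^1\times D_i$ are removed. So each leaf of the outside reaches $(S^1\setminus[0,1])\times\partial D_i$, where there is no cut, and enters an old inside. Therefore Lemma \ref{transitive} applies to $\Omega$.

\emph{Step 3: stringing the defects together.} On the $i$th new cylinder replace $J_{i,1}$ by $J_{i,\alpha(t)}$, where $\alpha=1$ near $0$ and $1$, and $\alpha=0$ near $1/2$. Call the result $\sigma_{1/2}$. It is joined to $\sigma_0$ by a compactly supported homotopy which is constant near the axes of the $e_i$. The $i$th cylinder now contains a lower and an upper half-defect, each having just one of the two ends of a defect.

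For each $i$, list the lower half-defect, then all defects of type $i$, then the upper half-defect. Join the top of the axis of each item to the bottom of the axis of the next by a positive transversal which prolongs these axes. By Lemma \ref{transitive} we may prescribe the homotopy classes of these arcs. By general position they are embedded, are disjoint, and otherwise miss all the axes. A leaf-preserving isotopy shrinks each defect into an arbitrarily thin neighborhood of its axis. So we can push the arcs off the defects and half-defects without changing their homotopy classes.

Along each arc the structure is integrable. Choose a field of complex frames along the arc, extending the frames of the adjacent defects. Levi-flat charts give, locally in the parameter $t$ of the arc, smooth families of germs of biholomorphisms from $(\bC^n,0)$ to the leaves, with these frames as derivatives. Convex combinations in a chart patch them into one family $c(t,x)$. Near its ends we take it to be the prolongation of the adjacent defect, which is defined and holomorphic on all of $E$, since $\alpha=0$ there. Let $\eta(t)$ equal $1$ at the ends and decrease rapidly to a small positive constant. Because $E$ is round, $c(t,\eta(t)x)$ is then a leaf-preserving embedding of an interval times $E$, holomorphic on each slice. These connecting cylinders can be taken disjoint from each other and, except for their end faces, from the defects.

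Concatenate the items of the $i$th list and their connecting cylinders, and reparametrize in $t$. We get a leaf-preserving embedding
\[
e_i':(0,1)\times D_i^+\to\Omega
\]
which agrees with $e_i$ near the ends. Along it the structure is $J_{i,\alpha(t)}$ for some function $\alpha$, and wherever $\alpha\neq1$ the embedding extends to $E$. So we can deform $\alpha$ to the constant $1$. This is a compactly supported homotopy from $\sigma_{1/2}$ to a structure $\sigma_1$, constant near the axes of the $e_i'$. We have $e_i'^*\sigma_1=e_i^*\sigma_0$. Moreover, since all the defects have been used, $\sigma_1$ is integrable outside the sets $e_i'((0,1)\times D_i)$.

Both framed axes, that of $e_i$ and that of $e_i'$, are paths of complex frames of $\sigma_{1/2}$. We choose the homotopy class of the last connecting arc, and then the frame field along it, so that these two paths are homotopic with fixed ends.

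\emph{Step 4: the insertion.} The tubes $e_i$ and $e_i'$ differ only over a compact interval of $t$. We apply Lemma \ref{isotopy} to them, in the open subset of $\Omega$ obtained by deleting the annuli $\{0,1\}\times(D_i^+\setminus D_i)$, where they are proper. (These annuli have codimension one and are free of defects. A path crossing one of them can be moved around its outer edge, and the attached cylinder makes no new loop in doing so: the complement of the annuli is the image of an embedding of $\Omega$ into itself, isotopic to the identity, obtained by sliding the edges of the cut outwards along them. This embedding preserves the leaves, so all choices in Step 3 can be made in this subset.)

We obtain a diffeomorphism $\phi$ with $\phi e_i=e_i'$, and a structure $\phi^*\sigma_1$ which is homotopic to $\sigma_0$ by a compactly supported homotopy, constant on the sets $e_i((0,1)\times D_i^+)$. By \eqref{complement}, the structure $\phi^*\sigma_1$ is integrable on $M\setminus\Sigma$, and the support of the homotopy is a compact subset of $M\setminus\Sigma$. Hence $\phi^*\sigma_1$ agrees with $\sigma_M$ near $\Sigma$, on both sides, and extends to a structure on $M$ homotopic to $\sigma_M$. Near $\Sigma_i$ it is given by $J_{i,1}$ near $\partial D_i$, and so is integrable there too. This is the required Levi-flat structure.
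\end{proof}

\begin{remark}
In the final structure, a leaf which used to run into a defect passes instead through $\Sigma_i$ into the old inside. There it may run into further defects, and the process repeats. This is why the foliation has to change, and why it is essential that the list of models be fixed before $\Sigma$ is chosen.
\end{remark}

\section{Classifying spaces}\label{classifying}

Holomorphic Haefliger structures of codimension $n$ have a classifying space $B\Gamma_n^{\bC}$, and the normal bundle defines a map $B\Gamma_n^{\bC}\to BU(n)$ \cite{Ha2}. A bundle is a normal bundle if and only if its classifying map lifts.

\begin{theorem}[\cite{La}, \cite{Ad}; see {\cite[Section 7]{JL}}]\label{connectivity}
The homotopy fiber of $B\Gamma_n^{\bC}\to BU(n)$ is $n$-connected.
\end{theorem}

This does not kill the obstruction groups on $M$, but it places the lifting problem in the stable range. We recall what is needed from fiberwise stable homotopy theory \cite{CJ}, \cite{MS}. Given a map $Z\to X$, regarded as a fibration, let $\bS_X[Z]$ be the spectrum over $X$ whose fibers are the suspension spectra $\Sigma^\infty (Z_x)_+$. A \emph{stable section} of $Z\to X$ is a right homotopy inverse of the augmentation $\bS_X[Z]\to\bS_X[X]$. Let $X$ be a CW complex.

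\begin{enumerate}
\item[(S1)] Stable sections of $Z\to Y$ and $Y\to X$ compose to one of $Z\to X$. A map $Z\to Z'$ over $X$ takes stable sections to stable sections.
\item[(S2)] If such a map is $q$-connected and $\dim X\leq q$, then a stable section of $Z'$ lifts to one of $Z$.
\item[(S3)] If the fibers of $Z\to X$ are $n$-connected, $\dim X\leq2n+1$, and there is a stable section, then there is a section.
\item[(S4)] A bundle over a finite complex, with compact Lie structure group and with fiber a closed manifold of Euler characteristic $1$, has a stable section.
\end{enumerate}

The first two statements follow from the definition and obstruction theory. For (S3), see also \cite{KW}: by Freudenthal's theorem, $Z_x$ maps by a $(2n+1)$-connected map to the homotopy fiber over $1$ of $\Omega^\infty\Sigma^\infty(Z_x)_+\to\Omega^\infty\Sigma^\infty S^0$. For (S4), the fiberwise transfer of \cite{BG}, followed by the augmentation, has degree $1$ on each fiber and is therefore an equivalence.

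We need one more source of stable sections. Let $W$ be a finite group and let
\[
S=\bigvee_{g\in W}S^2_g ,
\]
with $W$ permuting the spheres. Let $u\in H^2(S^{\times r};\bZ)$ be the sum, over the $r$ factors, of the classes dual to the sphere $S^2_1$.

\begin{lemma}\label{spheres}
Let $\widetilde Y\to Y$ be a principal $W$-covering of a finite complex, and let $x\in H^2(\widetilde Y;\bZ)$. Then there are positive integers $r$ and $q$, a map $Z\to Y$ with a stable section, and an equivariant map from the induced covering $\widetilde Z$ to $S^{\times r}$, under which $u$ pulls back to $qx$.
\end{lemma}

\begin{proof}
The infinite symmetric product $SP^\infty S$ is a $K(\bZ[W],2)$. Let $\mathbf B$ be its homotopy quotient by $W$. The base point gives a section $BW\subset\mathbf B$. Maps $Y\to\mathbf B$ lying over the classifying map of $\widetilde Y$ are classified by $H^2(Y;\bZ[W])=H^2(\widetilde Y;\bZ)$. Multiplication by $q$ corresponds to the self-map $\psi^q$ of $(\mathbf B,BW)$ induced by multiplication by $q$ in $SP^\infty S$.

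Fix $r\geq\dim Y$. The sum map $S^{\times r}\to SP^\infty S$ induces a map $\pi$ from the homotopy quotient of $S^{\times r}$ to $\mathbf B$, and $\pi$ classifies $u$. We shall take for $Z$ the homotopy pullback of $\pi$ by $\psi^q\circ x$.

Let $\cP$ be the fiber of the augmentation for $\pi$, with its homotopy groups above degree $r$ killed. The base point gives a section of $\pi$ over $BW$. The obstruction to extending it stably defines a class
\[
\epsilon\in H^1(\mathbf B,BW;\cP).
\]
Since $\dim Y\leq r$, it suffices to find $q$ with $(\psi^q)^*\epsilon=0$.

The symmetric group $\mathfrak S_r$ permutes the factors of $S^{\times r}$. It preserves $\pi$ and the section over $BW$, so it fixes $\epsilon$. The homotopy fiber $P$ of $\pi$ is the principal torus bundle over $S^{\times r}$ with Chern classes $gu$, $g\in W$. The ring $H^*(S^{\times r};\bQ)^{\mathfrak S_r}$ is the polynomial ring in these classes, modulo the monomials of degree greater than $r$. The invariant part of the $E_2$ term of the Serre spectral sequence of $P$ is thus a truncated Koszul complex. It follows that $H^j(P;\bQ)$ has no nonzero invariants for $1\leq j\leq2r$.

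The homotopy groups of $\cP$ are finitely generated, and are rationally the reduced homology groups of $P$ in degrees at most $r$. By the Atiyah--Hirzebruch spectral sequence, $H^1(\mathbf B,BW;\cP)$ is finitely generated and has no nonzero rational invariants. So $\epsilon$ has finite order $c$. It therefore comes from a class in $H^0(\mathbf B,BW;\cP/c)$. The spectrum $\cP/c$ has finitely many nonzero homotopy groups, all of them finite.

If $A$ is a finite $W$-module, $\psi^q$ acts on $H^p(W;H^{2j}(SP^\infty S;A))$ as multiplication by $q^j$. So each group $H^i(\mathbf B,BW;A)$ is annihilated by some $\psi^q$. Apply this to the lowest homotopy group of $\cP/c$. After pulling back, our class comes from a spectrum with fewer nonzero homotopy groups. Finitely many repetitions kill the class, and hence $\epsilon$.
\end{proof}

\section{The lifting problem}\label{lift}

\begin{theorem}\label{step2}
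Every complex vector bundle of rank $n$ on $M^{2n+1}$ is the normal bundle of a holomorphic Haefliger structure.
\end{theorem}

\begin{proof}
The Schubert cells of $BU(n)$ have even dimension, so the classifying map of the bundle factors through the $2n$-skeleton $X$. It is enough to treat the universal bundle $\xi$ on the finite complex $X$. By Theorem \ref{connectivity}, (S1) and (S3), it is enough to find a map $Z\to X$, having a stable section, such that the pullback of $\xi$ to $Z$ is a normal bundle.

\emph{The space $Z$.} Let $W=\mathfrak S_n$. Let $\widetilde Y\to X$ be the bundle of ordered orthogonal splittings $\xi=L_1\oplus\dots\oplus L_n$ into lines, and let $Y=\widetilde Y/W$. The fiber of $Y\to X$ has Euler characteristic $n!/n!=1$. Apply Lemma \ref{spheres} with $x=c_1(L_1)$. By (S4) and (S1), the resulting map $Z\to X$ has a stable section. By (S2) we may replace $Z$ by the $2n$-skeleton of a CW model.

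For $g\in W$ and $1\leq a\leq r$, project $S^{\times r}$ to its $a$th factor and collapse this factor onto $S^2_g$. Let $L_{g,a,+}$ be the pullback to $\widetilde Z$ of the line bundle of degree $1$ on the sphere, and let $L_{g,a,-}$ be its inverse. On the sphere choose continuous sections of these two bundles, each with a single zero, the two zeros being distinct from each other and from the base point. Their pullbacks $y_{g,a,\pm}$ have the property that, for each $a$, at most one of them vanishes at any point.

The equation $u=qx$ gives an isomorphism in the case $g=1$ of
\begin{equation}\label{relation}
L_{g(1)}^{\,q}\cong\bigotimes_a L_{g,a,+}.
\end{equation}
Its translates by $W$ give an equivariant family of such isomorphisms for all $g$.

Let $I$ be the $W$-set consisting of the indices $1,\dots,n$ and the \emph{auxiliary} indices $(g,a,\pm)$. The bundle $\bigoplus_{j\in I}L_j$ descends to a bundle $V$ on $Z$ with structure group $(\bC^*)^I\rtimes W$.

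\emph{A foliated quotient.} Let $\varepsilon_1,\dots,\varepsilon_n$ be the standard basis of $\bZ^n$, permuted by $W$. For vectors $v_1,\dots,v_r\in\bZ^n$ put
\[
\lambda_i=q(n-1)!\,\varepsilon_i,\qquad\lambda_{g,a,+}=gv_a,\qquad\lambda_{g,a,-}=g(v_a+\varepsilon_1).
\]
Choose the $v_a$ successively, so that no $\lambda_{g,a,\pm}$ lies in a proper subspace spanned by some of the $\lambda_i$ and of the $\lambda_{g',a',\pm}$ with $a'<a$. This excludes only finitely many proper affine subspaces at each stage.

The $\lambda_j$ define a $W$-equivariant surjective homomorphism $\lambda:(\bC^*)^I\to(\bC^*)^n$. The $i$th line bundle associated with it on $\widetilde Z$ is
\[
L_i^{\,q(n-1)!}\otimes\bigotimes_{g(1)=i}\ \bigotimes_a L_{g,a,+}^{-1}.
\]
By \eqref{relation} these $n$ bundles are equivariantly trivial. So the structure group of $V$ reduces to $G=\ker\lambda\rtimes W$.

Let $U'\subset\bC^I$ be the open set on which, for each $a$, at most one of the coordinates $(g,a,\pm)$ vanishes. Let $U\subset U'$ be the subset on which at most $n$ coordinates vanish altogether. The sections $y_{g,a,\pm}$, with zero in the first $n$ places, define a section of the bundle associated with $U'$. The set $U'\setminus U$ has real codimension at least $2n+2$, and $\dim Z\leq 2n$. So we can deform this section into the bundle associated with $U$.

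The Lie algebra of $G$ is $\mathfrak g=\{k\in\bC^I:\sum k_j\lambda_j=0\}$, and its infinitesimal action at $y$ is $k\mapsto(k_jy_j)$. For $y\in U$, the vectors $\lambda_j$ with $y_j=0$ are linearly independent, by the choice of the $v_a$. Hence $G$ acts locally freely on $U$. The orbits of its identity component form a $G$-invariant holomorphic foliation of codimension $n$.

In local trivializations our section is given by maps $s_\alpha$ to $U$, with $s_\alpha=g_{\alpha\beta}s_\beta$ and $g_{\alpha\beta}$ taking values in $G$. Compose the $s_\alpha$ with local holomorphic submersions to $\bC^n$ defining the foliation. Nearby elements of $G$ induce the same map between local leaf spaces. So the $g_{\alpha\beta}$ induce transition germs $\gamma_{\alpha\beta}$, and we obtain a holomorphic Haefliger structure on $Z$.

\emph{Its normal bundle.} We have $\nu=V/\underline{\mathfrak g}$, where $\underline{\mathfrak g}$ is the flat bundle associated with the $W$-module $\mathfrak g$. Projection to the auxiliary coordinates identifies $\mathfrak g$ with the permutation module on the auxiliary indices. On the sphere, the sum of the line bundles of degrees $1$ and $-1$ is trivial. Pulling back one trivialization, we trivialize all the $L_{g,a,+}\oplus L_{g,a,-}$ equivariantly. Thus the auxiliary part of $V$ is also isomorphic to $\underline{\mathfrak g}$, and
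\[
\nu\oplus\underline{\mathfrak g}\cong V\cong\xi\oplus\underline{\mathfrak g}.
\]
So $\nu$ and $\xi$ are stably isomorphic on $Z$. They have rank $n$ and $\dim Z\leq2n$, so they are isomorphic.
\end{proof}

\section{The theorem}

\begin{proof}[Proof of Theorem \ref{mainresult}]
By Theorem \ref{step2}, the complex bundle $(H,J)$ is the normal bundle of a holomorphic Haefliger structure. Theorem \ref{step1} then gives the homotopy.
\end{proof}

\begin{corollary}
A closed orientable manifold of odd dimension has a smooth codimension one foliation by complex manifolds if and only if it has an almost contact structure.
\end{corollary}

In dimension five the condition is the vanishing of the integral Stiefel--Whitney class $W_3$ \cite{Gr}. In every odd dimension it holds for contact manifolds, for stably parallelizable manifolds, and for the product of a circle with any closed almost complex manifold. In particular the standard and exotic spheres of odd dimension carry Levi-flat structures, which settles the question left open in \cite{MV2}.

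\begin{remark}
Two natural strengthenings of the theorem are false. The structure cannot in general be real analytic, because a closed manifold with finite fundamental group has no real analytic foliation of codimension one \cite{Ha1}. Nor can the foliation be prescribed. If $X$ is a closed almost complex $4$-manifold with no complex structure \cite{VdV}, then the product foliation of $X\times S^1$ cannot have complex leaves, although its tangent field is homotopic to that of a foliation which does.
\end{remark}

\begin{remark}
We have not treated Levi-flat structures of codimension $k\geq2$. There Bott's vanishing theorem already restricts the underlying plane field. It is natural to ask whether the only condition is that this field be homotopic to a foliation.
\end{remark}

\end{document}
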